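# Limit theory for likelihood ratios in multiple isotonic regression

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the likelihood ratio statistic $\Lambda_n(\theta)$ for the hypothesis $f_0(x_0)=\theta$ in isotonic regression with $d\ge2$ covariates, under random design and Gaussian errors. Suppose that $f_0$ has a second order expansion at $x_0$ with positive partial derivatives. We show that the $\chi^2_1$ critical value is asymptotically valid in every dimension, and that the resulting tuning-free confidence interval has length $n^{-(d-1)/d^2+o(1)}$. For $d\ge3$ this is shorter, by a power of $n$, than the local minimax rate $n^{-1/(d+2)}$ attained by block estimators.

For $d\ge4$ we find the limit of the whole likelihood ratio process:
$$\Lambda_n\big(f_0(x_0)+\lambda\rho_n\big)\to 2\tau_d\,\mathrm{Cap}_d\,|\lambda|^d\quad\text{in probability}.$$
Here $\rho_n\asymp n^{-(d-1)/d^2}$ is explicit, $\tau_d$ is a surface tension generated by the noise, and $\mathrm{Cap}_d$ is a nonlinear capacity. The limit is neither random nor quadratic, so the Wilks phenomenon of univariate isotonic regression fails.

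## 1. Introduction

### 1.1. Overview

Pointwise inference for a monotone function rests on two kinds of limit theorems. Both are well understood for a single covariate.

The first kind concerns estimators. The isotonic least squares estimator (LSE) converges at rate $n^{-1/3}$ to a multiple of Chernoff's distribution [Br70], and the multiple involves an unknown derivative.

The second kind concerns likelihood ratios. By [BW01, Ba07], the likelihood ratio statistic for the value at a point has a nondegenerate limit law free of nuisance parameters. This Wilks phenomenon gives confidence intervals that need neither a bandwidth nor a derivative estimate.

With several covariates the theory has centred on the first kind. Han and Zhang [HZ20] obtained the limit law of the max-min block estimator, at the locally minimax rate $n^{-1/(d+2)}$ when the partial derivatives are positive. Deng, Han and Zhang [DHZ21] turned it into confidence intervals, and Wang and Ghosal [WG23] gave Bayesian counterparts. Both [HZ20, Section 5] and [DHZ21, Section 1] raise the question of extending the likelihood ratio approach to several covariates. That question is the subject of this paper.

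We observe
$$Y_i=f_0(X_i)+\sigma\xi_i,\qquad i=1,\dots,n,$$
where $f_0$ belongs to the class $\mathcal F_d$ of coordinate-wise nondecreasing functions on $[0,1]^d$. For $x_0\in(0,1)^d$, twice the log likelihood ratio is
$$\Lambda_n(\theta)=\frac1{\sigma^{2}}\Big[\min_{f\in\mathcal F_d,\ f(x_0)=\theta}\sum_i(Y_i-f(X_i))^2-\min_{f\in\mathcal F_d}\sum_i(Y_i-f(X_i))^2\Big].$$
This is a convex function of $\theta$, so $I_n=\{\theta:\Lambda_n(\theta)\le c_*\}$ is an interval for each critical value $c_*>0$. Two obstacles stand in the way of a theory for $I_n$.

- **(O1)** The LSE optimizes over all upper sets, and the partial sum process indexed by these sets is not tight. There is no Gaussian limit problem to which a continuous mapping argument could be applied.
- **(O2)** The global risk of the LSE is $n^{-1/d}$ up to logarithms [HWCS19]. For $d\ge3$ this corresponds to errors much larger than $n^{-1/(d+2)}$, so global bounds cannot localize the problem.

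Our main contribution is to show that the method works in spite of this. The ordinary $\chi^2_1$ critical value is valid for all $d\ge2$, and $I_n$ has length $n^{-(d-1)/d^2+o(1)}$. For $d\ge4$ we determine the limit of $\Lambda_n$, and with it the endpoints of $I_n$ to first order.

The mechanism is the lack of tightness in (O1). By fitting noise at the scale of the design spacing, the level surfaces of the LSE acquire a surface tension. A constraint at $x_0$ must bend these surfaces, and the cost of bending dominates the likelihood ratio.

Several ideas in the proofs come from elsewhere.

- Invariance under volume-preserving coordinate scalings, and the geometric mean that it produces, are classical for longest chains; see [CEH14].
- Our fluctuation exponent for level surfaces is the one found for surfaces with Dirichlet energy in a Brownian potential [DEP25]; see also [OPW25]. Those works use an exact shear symmetry that is absent here.
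- We use the subadditive method of [DM86] and a finite-scale form of the doubling of variables in [IL90].
- Gaussian concentration is applied to convex-constrained least squares in [Ch14], and to global likelihood ratio tests in [HSS22].

Section 2 states the results, Section 3 outlines the proofs, and Section 4 discusses what remains open. Sections 5–8 contain the proofs.

### 1.2. Notation

"Monotone" means coordinate-wise nondecreasing. Put $\mathbf 1=(1,\dots,1)$, $\ell(x)=\sum_kx_k$, $H=\{\ell=0\}$ and $G(p)=(\prod_kp_k)^{1/d}$. We write $x=(y,z)$ for $x=y+z\mathbf 1/d$, where $y\in H$ and $z=\ell(x)$. Cubes and boxes are closed and axis-parallel. For a function $g$, put $g_R=Rg(\cdot/R)$.

Let $\mathcal P=\{(X_i,\xi_i)\}$ be a unit Poisson process on $\mathbb R^d$ with independent $N(0,1)$ marks. We write $\langle\xi,g\rangle=\sum_i\xi_ig(X_i)$, $\langle g,g'\rangle=\sum_i g(X_i)g'(X_i)$ and $\|g\|^2=\langle g,g\rangle$, summing over the domain in question.

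Given a large parameter $t$, an event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(t^{-k})$ for every $k$. We write $A\prec B$ if $|A|\le t^\epsilon B$ w.o.p. for every $\epsilon>0$. All sets below lie within distance $t^C$ of the origin. Hence w.o.p. every cube of side $r\ge t^\epsilon$ contains between $r^d/2$ and $2r^d$ points.

We use three standard results.

- **(T1)** [Bo75] If $F$ is a 1-Lipschitz function of a standard Gaussian vector and $\mathbb P(F\le m)\ge p$, then $\mathbb P(F>m+s)\le1-\Phi(\Phi^{-1}(p)+s)$ for $s\ge0$.
- **(T2)** [LP17] A Poisson process $\Pi$ with intensity $\nu$ satisfies the Poincaré inequality $\mathrm{Var}\,F\le\mathbb E\int(F(\Pi+\omega)-F(\Pi))^2d\nu$ and the Mecke formula $\mathbb E\sum_{\omega\in\Pi}g(\omega,\Pi)=\mathbb E\int g(\omega,\Pi+\omega)\,d\nu$.
- **(T3)** [Bu73] For $p\ge2$, the $L^p$ norm of a centred martingale is at most $C_p$ times the sum of the $L^p$ norms of its conditional square function and its largest increment.

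## 2. Limit theory

### 2.1. Assumptions

**Assumption A.** We have $f_0\in\mathcal F_d$, and $f_0(x)=f_0(x_0)+\nabla f_0(x_0)\cdot(x-x_0)+O(|x-x_0|^2)$ as $x\to x_0$, with $\partial_kf_0(x_0)>0$ for all $k$.

**Assumption B.** The $\xi_i$ are i.i.d. $N(0,1)$ and independent of the i.i.d. design points $X_i$. The design density $\pi$ is a product of positive marginal densities, each Lipschitz near the corresponding coordinate of $x_0$.

### 2.2. Main results

**Theorem 1.** *Let $d\ge2$ and suppose Assumptions A and B hold. For every $c_*>0$,*
$$\limsup_{n\to\infty}\mathbb P\big(\Lambda_n(f_0(x_0))>c_*\big)\le\mathbb P(\chi^2_1>c_*).$$

To describe the limit, define
$$\tau_d=\lim_{r\to\infty}r^{-d}\,\mathbb E\sup\big\{\langle\xi,v-\ell\rangle: v\text{ monotone on }[0,r]^d,\ v=\ell\text{ on the boundary}\big\},$$
$$\mathrm{Cap}_d=\inf\Big\{\int_{\mathbb R^d}\big[1-G(\mathbf 1+\nabla\psi)\big]:\ \psi\in C_c^\infty,\ \psi(0)\ge1,\ \partial_k\psi>-1\text{ for all }k\Big\},$$
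$$\rho_n=\sigma^{1/d}\Big(\frac{\prod_k\partial_kf_0(x_0)}{n\,\pi(x_0)}\Big)^{(d-1)/d^2}.$$

**Theorem 2.** *Let $d\ge4$ and suppose Assumptions A and B hold. Then $\tau_d$ and $\mathrm{Cap}_d$ are finite and positive, and*
$$\Lambda_n\big(f_0(x_0)+\lambda\rho_n\big)\to2\tau_d\,\mathrm{Cap}_d\,|\lambda|^d$$
*in probability, uniformly for $\lambda$ in compact sets. In particular, $\Lambda_n(f_0(x_0))\to0$ in probability, and the endpoints of $I_n$ are*
$$f_0(x_0)\pm(1+o_P(1))\Big(\frac{c_*}{2\tau_d\mathrm{Cap}_d}\Big)^{1/d}\rho_n .$$

**Theorem 3.** *Let $d\ge2$ and suppose Assumptions A and B hold. For all $c_*,\epsilon>0$, with probability tending to one, $I_n$ has length at least $n^{-\epsilon}\rho_n$ and lies within distance $n^\epsilon\rho_n$ of $f_0(x_0)$.*

**Remark 1.** Since $\sigma^{-2}$ enters $\Lambda_n$ only as a factor, the theorems remain true when any consistent estimator of $\sigma^2$ is used in $\Lambda_n$.

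### 2.3. Comparison of local rates

The table gives the exponent $\gamma$ in the length $n^{-\gamma}$.

| | $d=2$ | $d=3$ | $d=4$ | general $d$ |
|---|---|---|---|---|
| block intervals [DHZ21] | $1/4$ | $1/5$ | $1/6$ | $1/(d+2)$ |
| likelihood ratio intervals | $1/4$ | $2/9$ | $3/16$ | $(d-1)/d^2$ |

For $d\ge3$ the likelihood ratio interval is superefficient. This is consistent with the local minimax bound of [HZ20], because Theorem 1 is not uniform over $\mathcal F_d$. That bound uses monotone functions contiguous to $f_0$ whose values at $x_0$ differ from $f_0(x_0)$ by order $n^{-1/(d+2)}$. By Theorem 3 and contiguity, the coverage of $I_n$ tends to zero along them when $d\ge3$. The gain comes from the second order expansion in Assumption A, which the procedure exploits without tuning.

## 3. Outline of the proofs

Rescale so that the design has unit intensity and the signal is close to $\ell$. The noise then has size $T\asymp n^{1/d}$.

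(a) A monotone function confined to a neighbourhood of a smooth profile $g$ can gain about $\tau_d\int G(\nabla g)$ from the noise (Lemma 3).

(b) It follows that the displacement $\zeta$ of a level surface of the LSE approximately solves $(\tau_d/d)\Delta\zeta=\zeta/T$. We prove this in a viscosity sense at finite scales. The barriers are isotonic regressions of auxiliary signals on the same data points and noise.

(c) The accuracy of the barriers depends on the fluctuations of these auxiliary regressions. The viscosity property makes their level surfaces Hölder continuous, which improves the bound on their fluctuations. Iterating gives Proposition 1.

(d) For $d\ge4$, imposing the value $\theta$ at the origin changes the fit substantially only within distance $O(\theta)$. By (a) this costs $\tau_d\mathrm{Cap}_d\theta^d$, and the likelihood ratio is $2/T$ times the cost.

(e) For $d=2,3$, the square root of a one-sided likelihood ratio is a 1-Lipschitz function of the noise. We show that its conditional median given the design is asymptotically zero, and apply (T1).

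## 4. Discussion and final remarks

We do not obtain the limit law of the LSE itself, nor that of $\Lambda_n(f_0(x_0))$ for $d=2,3$. We expect the latter to be nondegenerate for $d=2$. For $d=3$ we expect the statistic to be of order $1/\log n$, because a disc has zero capacity in the plane. Our estimates lose factors $n^\epsilon$ and cannot show this.

The proofs use the invariance of the design under coordinate scalings. They do not cover lattice designs, dependent covariates, or points with vanishing derivatives.

## 5. Localization of the least squares estimator

Lemmas 1–7 are proved in Section 8. We write $\tau=\tau_d$.

### 5.1. Rescaling and level sets

By the probability integral transform in each coordinate, we may assume $\pi\equiv1$. Put $g_0=G(\nabla f_0(x_0))$ and apply the maps
$$x_k\mapsto n^{1/d}\partial_kf_0(x_0)(x-x_0)_k/g_0,\qquad Y\mapsto n^{1/d}(Y-f_0(x_0))/g_0 .$$
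The design becomes $n$ uniform points in a box of volume $n$. The data become $f(X_i)+T\xi_i$, where
$$T=\sigma n^{1/d}/g_0,\qquad |f(x)-\ell(x)|\le C|x|^2/T .$$
The length $\rho_n$ becomes $T^{1/d}$.

The ball $\{|x|\le2T^{3/4}\}$ has vanishing design probability. We can therefore couple the sample with $\mathcal P$ so that the two agree in this ball with probability tending to one. Statements about the LSE are made on this event.

The *reflection* $(x,\xi,f,u)\mapsto(-x,-\xi,-f(-\cdot),-u(-\cdot))$ preserves all our hypotheses. We usually prove only one of two mirror-image statements.

For a monotone signal $f$ and $t>0$, define
$$\mathcal E(u)=\langle\xi,u-f\rangle-\frac{\|u-f\|^2}{2t},\qquad S_c(U)=\sum_{X_i\in U}\Big(\xi_i+\frac{f(X_i)-c}t\Big).$$
For the rescaled data $t=T$, the LSE maximizes $\mathcal E$, and the likelihood ratio is
$$\Lambda(\theta)=\frac2T\Big[\max\mathcal E-\max_{u(0)=\theta}\mathcal E\Big].$$
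Maximizers are unique at the design points, and we fix measurable monotone extensions. The layer-cake formula gives
$$\mathcal E(u)-\mathcal E(v)=\int\big[S_c(\{u>c\})-S_c(\{v>c\})\big]\,dc.\tag{5.1}$$

Suppose $u$ maximizes $\mathcal E$ over monotone functions lying between two monotone, possibly infinite, bounds $a\le b$. Then
$$\{u>c\}\text{ maximizes }S_c\text{ over upper sets }U\text{ with }\{a>c\}\subset U\subset\{b>c\}.\tag{5.2}$$
Indeed, $u$ can be lowered slightly at the design points of $\{u>c\}\setminus U$, and raised slightly at those of $U\setminus\{u>c\}$. So $S_c$ is nonnegative on the first set and nonpositive on the second. Prescribed continuous boundary values and a prescribed value at the origin are constraints of this form.

Let $A$ be closed and convex. An upper set $U$ is *optimal in $A$ for the field $\phi$* if it maximizes $\sum_{X_i\in U\cap A}(\xi_i+\phi(X_i))$ among upper sets with the same trace on $\partial A$. This property passes to closed convex subsets, since upper sets that agree on the boundary can be glued. A monotone $u$ is a *solution for $(f,t)$* on $A$ if each $\{u>c\}$ is optimal in $A$ for the field $(f-c)/t$.

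Testing with $U\cap U'$ and $U\cup U'$ gives the following principle.

> **Comparison.** Let $U,U'$ be optimal in $A$ for $\phi,\phi'$, and put $W=(U\setminus U')\cap A$. If $W$ misses $\partial A$ and $\phi<\phi'$ on $W$, then $W$ contains no design point.

For an upper set $U$, put $\zeta_U(y)=-\inf\{z:(y,z)\in U\}$. This function is Lipschitz with a constant depending only on $d$. For a solution $u$, put $\zeta_c=c+\zeta_{\{u>c\}}$, which vanishes if $u=\ell$.

**Lemma 1.** *Let $\mu$ be $\sum\xi_i\delta_{X_i}$ or $\sum\delta_{X_i}-dx$. For a cube $Q$ of side $r\ge1$, let $\mathcal N(Q)=\sup|\mu(Q\cap U\setminus U')|$, the supremum being over upper sets $U,U'$. Then $\mathcal N(Q)\prec r^{d-1}$ uniformly in $Q$. If $d\ge3$, then $\mathbb E\mathcal N(Q)\le Cr^{d-1}$. The same bounds hold for the rescaled i.i.d. sample.*

By layer-cake, $|\int_Qv\,d\mu|\le3\|v\|_\infty\mathcal N(Q)$ for every monotone $v$.

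**Lemma 2.** *On a box, let $f$ be monotone and within $C\sqrt t$ of a $C$-Lipschitz function. Let $u$ maximize $\mathcal E$ subject to continuous monotone boundary values within $Z$ of $f$. Then $(|u-f|-Z)_+\prec\sqrt t$ uniformly. The LSE satisfies $|u-f|\prec\sqrt T$ uniformly on $\{|x|\le T^{3/4}\}$.*

**Lemma 3.** *Let $d\ge3$. The limit $\tau$ exists in $(0,\infty)$. Given a cube $Q$ and $K,\epsilon>0$, there are $K',\delta>0$ such that the following holds for all large $R$ and all $g$ with $\|g\|_{C^2(Q)}\le K$ and $\partial_kg\ge1/K$.*

*(a) There is a random monotone $v$ on $RQ$, equal to $g_R$ on the boundary, with $|v-g_R|\le K'$ and*
$$R^{-d}\,\mathbb E\langle\xi,v-g_R\rangle\ge\tau\int_QG(\nabla g)-\epsilon.$$

*(b) We have*
$$R^{-d}\,\mathbb E\sup\{\langle\xi,v-g_R\rangle:v\text{ monotone on }RQ,\ |v-g_R|\le\delta R\}\le\tau\int_QG(\nabla g)+\epsilon.$$

### 5.2. Reference problems

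Let $M$ be a symmetric operator on $H$, extended by $M\mathbf 1=0$. The method of characteristics [Ev10, Section 3.2] gives a smooth $F$ near the origin with
$$G(\nabla F)=1,\qquad F|_H=\tfrac12y^\top My,\qquad\nabla F(0)=\mathbf 1 .$$
Differentiating the equation shows that $\nabla^2F(0)=M$.

Fix a small cube $Q_0$ centred at the origin and $a\in(0,1/2)$, and put $\kappa=t^{a-1}$. The *reference solution* $u$ maximizes $\mathcal E$ on $Q_0/\kappa$ for the signal $f=F_{1/\kappa}$, subject to $u=f$ on the boundary. Its error $w=u-f$ satisfies $|w|\le C/\kappa$ and $|w|\prec\sqrt t$. Points of $Q_0/(2\kappa)$ are called *inner*.

Translations and positive diagonal maps of determinant one preserve the order and the law of $\mathcal P$. We can therefore *place* a reference problem so that a chosen inner point goes to any given point, with any gradient $p$ satisfying $G(p)=1$. We may also add a constant to $f$. If the point goes to the origin, with $f(0)=0$, then
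$$f(x)=p\cdot x+\tfrac\kappa2x^\top M^*x+O(\kappa^2|x|^3),\tag{5.3}$$
where $\|M^*-M\|$ is small when $Q_0$ and $|p-\mathbf 1|$ are small.

**Lemma 4.** *There is a deterministic $x^*\in Q_0/(4\kappa)$ with $\mathbb Ew(x^*)\le t^{o(1)}\kappa t$. If $d\ge3$, $\epsilon>0$, $Q_0$ is small enough and $t$ is large, we can arrange that*
$$\mathbb Ew(x^*)\le\kappa t\big(\tfrac\tau d\operatorname{tr}M+\epsilon\big).$$

**Lemma 5.** *For a deterministic $\Sigma\subset Q_0/\kappa$ of volume $|\Sigma|\ge1$, the sum $\Xi=\sum_{X_i\in\Sigma}w(X_i)$ satisfies $\Xi-\mathbb E\Xi\prec t|\Sigma|^{1/2}$.*

**Lemma 6.** *Let $\kappa=t^{a-1}$, let $\epsilon$ be small, and define $\rho$ by $\kappa\rho^2=t^{1/2+2\epsilon}$. Let $u$ be a polynomially bounded solution for $(f,t)$ on $\{|x|\le2\rho\}$. Suppose that on this ball $|f-\ell|\le K\kappa|x|^2$ and, w.o.p., $|u-f|\le t^{1/2+\epsilon}$. Then, with $\beta=\kappa t^{1+8\epsilon}$ and $t$ large,*
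$$|\mathbb Eu(0)|\le\beta,\qquad\mathbb P(u(0)>\beta)\le\tfrac12+o(1).$$

### 5.3. The equation for level surfaces

Let $d\ge3$ and $\alpha\in(0,1)$. Put $r(\kappa)=\kappa^{-1/(2-\alpha)}$.

**Property $(V_\alpha)$.** For all $K,\epsilon>0$ there is $\delta>0$ such that the following holds w.o.p. as $T\to\infty$. Let $\kappa\in[T^{-K},T^{-1/K}]$, $r=r(\kappa)$, $q\in H$ with $|q|\le\delta$, and $\|M\|\le K$. Let $U$ be any upper set, and let $x_1=(y_1,z_1)$ satisfy $z_1=-\zeta_U(y_1)$ and $|x_1|\le T^K$. Suppose that
$$\zeta_U(y_1+y)\le\zeta_U(y_1)+q\cdot y+\tfrac\kappa2y^\top My\qquad(|y|\le r),$$
and that $U$ is optimal for a field $\phi$ in
$$\mathcal Z=\{|y-y_1|\le r,\ |z-z_1+q\cdot(y-y_1)|\le\kappa r^2\}.$$
Then $\frac\tau d\kappa\operatorname{tr}M+\sup_{\mathcal Z}\phi\ge-\epsilon\kappa$.

We use this property as follows. Suppose $\zeta_U-\varphi$ is maximal at $y_1$ on the ball of radius $r(\kappa)$ about $y_1$. Suppose also that $\nabla\varphi(y_1)$ is small and that $\nabla^2\varphi$ is $O(\kappa)$, with oscillation $o(\kappa)$ on this ball. Then
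$$\tfrac\tau d\Delta\varphi(y_1)+\sup_{\mathcal Z}\phi\ge-\epsilon\kappa .\tag{5.4}$$
Reflection gives the corresponding statement at minima.

**Lemma 7.** *Assume $(V_\alpha)$. Let $u$ be a solution for $(f,t)$ on $\{|x|\le t^b\}$ for some $b>(3-\alpha)/4$. Suppose that $|u-f|\prec\sqrt t$ and $|f-\ell|\le Kt^{\alpha/2-1}|x|^2$ there. Then, uniformly in $|c|\le\sqrt t$ and $|y|\le\sqrt t$,*
$$\zeta_c(y)\prec t^{\alpha/2},\qquad\zeta_c(y)-\zeta_c(0)\prec1+|y|^\alpha .$$
*In particular, $u-\ell\prec t^{\alpha/2}$ uniformly for $|y|\le\sqrt t$ and $|z|\le\sqrt t/2$.*

**Proposition 1.** *For $d\ge3$, property $(V_\alpha)$ holds for all $\alpha\in(\alpha_d,1)$, where $\alpha_d=\max\{(5-d)/3,0\}$.*

*Proof.* Say that $(C_a)$ holds if, for every reference problem with exponent $a$, there is $\gamma>0$ such that at each inner point, w.o.p.,
$$\mathbb Eu(x-h\mathbf 1)-h\le u(x)\le\mathbb Eu(x+h\mathbf 1)+h,\qquad h=t^{a-\gamma}.$$

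**(Step 1: concentration).** Let $\Sigma$ be a deterministic set on which $|f-f(x)|\le Ch$ and, w.o.p., $u(x)\le u\le u(x+Ch\mathbf 1)$. The number of design points in $\Sigma$ differs from $|\Sigma|$ by $\prec|\Sigma|^{1/2}$, and $|w|\le t$. So Lemma 5 gives, w.o.p.,
$$u(x)\le\mathbb Eu(x+Ch\mathbf 1)+C'h+t^{1+\epsilon}|\Sigma|^{-1/2}.\tag{5.5}$$
Taking $\Sigma=[x,x+h\mathbf 1]$ with $h=t^{2/(d+2)}$, and reflecting, proves $(C_a)$ for $a\in(2/(d+2),1/2)$.

Now assume $(V_\alpha)$ for some $\alpha>\alpha_d$. Put $\nu=2/(d-1+3\alpha)$, so that $\nu<1/2$, and let $a\in(\alpha\nu,\alpha/2]$. Place $x$ at the origin with gradient $\mathbf 1$, and take
$$\Sigma=\{|y|\le t^\nu,\ h'\le z\le2h'\},\qquad h'=t^{\alpha\nu+\epsilon}.$$
By the Hölder bound in Lemma 7, w.o.p. $u(0)\le u\le u((0,3h'))$ on $\Sigma$. Also $|f|\le Ch'+Ct^{a-1+2\nu}$ on $\Sigma$, and $t|\Sigma|^{-1/2}\le Ct^{\alpha\nu}$. All these exponents are less than $a$ for small $\epsilon$. Hence (5.5) gives $(C_a)$.

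**(Step 2: barriers).** We show that $(C_a)$ implies $(V_\alpha)$ for every $\alpha\in(2a,1)$. By Lemma 6 applied at each inner point, $(C_a)$ and monotonicity give
$$w\prec\kappa t\quad\text{uniformly over inner points}.\tag{5.6}$$

Suppose the conclusion of $(V_\alpha)$ fails. Then $\phi<\kappa\phi_0$ on $\mathcal Z$, where $\phi_0=-\frac\tau d\operatorname{tr}M-\epsilon$. Define $t$ by $\kappa=t^{a-1}$. Fix $\epsilon'$ much smaller than $\epsilon$, and choose $M'$ from a finite set so that $M+\epsilon'I\le M'\le M+2\epsilon'I$ on $H$.

By Lemma 4 and $(C_a)$, the reference problem for $M'$ has a deterministic inner point at which, w.o.p.,
$$w\le\kappa t\big(\tfrac\tau d\operatorname{tr}M'+2\epsilon'\big).$$
Place this point at $x_2=x_1+t^\eta\mathbf 1$, for a small $\eta>0$. Give it the gradient $(\mathbf 1+q)/G(\mathbf 1+q)$ and the value $f(x_2)=\kappa t(\phi_0+\epsilon/2)$. Then the reference solution satisfies $u(x_2)<0$.

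Rounding $\kappa$, $q$ and $x_2$ to a grid of polynomial size changes the estimates below by $o(\kappa t)$. So w.o.p. these bounds hold for all the placements that we need.

Define
$$g(x)=z-z_1+q\cdot(y-y_1)+\tfrac\kappa2(y-y_1)^\top M(y-y_1),$$
$$A=\{|y-y_1|\le t^{1/2+\eta},\ |z-z_1+q\cdot(y-y_1)|\le\kappa t^{1+3\eta}\}.$$
Since $\alpha>2a$, we have $A\subset\mathcal Z$ for small $\eta$, and $g\ge0$ on $U\cap A$. If $Q_0$ and $\delta$ are small in terms of $\epsilon'$ and $K$, then (5.3) and $a<1/2$ give
$$f\ge\kappa t\big(\phi_0+\tfrac\epsilon3\big)+\frac g{G(\mathbf 1+q)}+\frac{\epsilon'}4\kappa|y-y_1|^2\quad\text{on }A.\tag{5.7}$$

Let $W=(U\cap A)\setminus\{u>0\}$. On $W$, (5.7) gives $f/t>\phi$, and (5.6) gives $f\le\kappa t^{1+\eta}$. By (5.7) again, $g$ and $\kappa|y-y_1|^2$ are at most $C\kappa t^{1+\eta}$ on $W$. So $W$ misses $\partial A$, and by comparison it contains no design point.

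But the interior of $[x_1,x_2]$ contains a design point. This point lies in $U$, and there $u\le u(x_2)<0$. This is a contradiction.

**(Step 3: iteration).** Steps 1 and 2 give $(V_\alpha)$ for $\alpha>4/(d+2)$. They also show that $(V_\alpha)$, with $\alpha>\alpha_d$, implies $(V_{\alpha'})$ for all $\alpha'>4\alpha/(d-1+3\alpha)$. The iterates of this map decrease to $\alpha_d$. ∎

From now on $u$ denotes the LSE. By Lemmas 2 and 7 and Proposition 1, for $d\ge3$ and $\alpha\in(\alpha_d,1)$,
$$u-\ell\prec T^{\alpha/2}\quad\text{uniformly for }|y|\le\sqrt T,\ |z|\le\sqrt T/2.\tag{5.8}$$

For $\theta>u(0)$, let $\tilde u$ be a maximizer subject to $\tilde u(0)=\theta$. We may assume that
$$\tilde u=u\ \text{ where }u\notin[u(0),\theta),\qquad u\le\tilde u\le\theta\ \text{ elsewhere}.\tag{5.9}$$
To see this, replace $\tilde u$ by $u$ on the first set and by $(\tilde u\vee u)\wedge\theta$ on the second. At a level $c\notin[u(0),\theta)$, the new level set is that of $u$. At the other levels it is $(\{\tilde u>c\}\cup\{u>c\})\cap\{u\ge u(0)\}$. By (5.2), used at level $c$ and at a level just below $u(0)$, neither the union nor the intersection decreases $S_c$. So by (5.1) the new function is also a maximizer.

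The function $\tilde u$ is a solution on closed convex subsets of the domain that avoid the origin. We write $\tilde\zeta_c$ for its level functions. Strong concavity of $\mathcal E$ gives
$$\Lambda(\theta)\ge\|\tilde u-u\|^2/T^2.\tag{5.10}$$

## 6. Proof of Theorem 2

By reflection and convexity, it suffices to prove that $\Lambda(\theta)\to2\tau\mathrm{Cap}_d\lambda^d$ for $\theta=\lambda T^{1/d}$ and fixed $\lambda>0$, and that $\mathrm{Cap}_d>0$.

Since $d\ge4$, we can fix $\alpha\in(\alpha_d,2/d)$. Then (5.8) gives $|u-\ell|\le h$ in the region stated there, where $h$ is smaller than $\theta$ by a power of $T$.

**(Step 1: localizing the constraint).** We claim that for each $\epsilon>0$ and each sufficiently large centred cube $Q_1$, w.o.p.,
$$\tilde u\le u+2\epsilon\theta\quad\text{on }\theta Q_1\setminus\tfrac12\theta Q_1.\tag{6.1}$$

Let $c\in[u(0),\theta)$. By (5.9), $\tilde\zeta_c\le2\theta$ for $|y|\le\sqrt T$. Take small $s\in(0,d-3)$ and $\epsilon_1>0$, and a large $K$. Define $\varphi=\varphi_1+\varphi_2$, where
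$$\varphi_1=2\theta\,(K\theta/|y|)^s,\qquad\varphi_2=\kappa_2(T^{1+5\epsilon_1}+|y|^2),\qquad\kappa_2=T^{\alpha/2-1+\epsilon_1}.$$
Let $\kappa_2\rho_1^2=T^{1/2+2\epsilon_1}$. Then $\tilde\zeta_c\le\varphi$ for $|y|\le K\theta$. As in Step 1 of the proof of Lemma 7, the same holds for $\rho_1/2\le|y|\le\rho_1$.

Suppose $\tilde\zeta_c-\varphi$ has a positive maximum at a point $y_1$ between these two regions. Put $\kappa=\varphi_1(y_1)/|y_1|^2+\kappa_2$. We check that $r(\kappa)=o(|y_1|)$. For $|y_1|\le\sqrt T$ this follows from $\varphi_1\ge\theta T^{-s/2}\gg|y_1|^\alpha$. For larger $|y_1|$ it follows from $r(\kappa_2)=o(\sqrt T)$.

In particular $\mathcal Z$ avoids the origin. The slope of $\varphi$ at $y_1$ is $O(1/K)$. As in the proof of Lemma 7, the field on $\mathcal Z$ is at most $-\varphi(y_1)/(2T)\le-\kappa_2T^{5\epsilon_1}/2$. Finally,
$$\Delta\varphi=-s(d-3-s)\varphi_1/|y|^2+O(\kappa_2).$$
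So the left side of (5.4) is at most $-c_0\kappa$, with $c_0>0$ independent of $K$. This is a contradiction for large $K$.

Hence $\tilde\zeta_c\le\varphi\le\epsilon\theta$ for $K'\theta\le|y|\le\sqrt T$, if $K'$ is large. In that region, either $\tilde u=u$ or $\tilde u\le\ell+\epsilon\theta$. For $|z|\ge2\theta$ we have $\tilde u=u$ by (5.9). This proves (6.1).

**(Step 2: reduction to a cube).** Let $Q=\theta Q_1$. Let $\mathcal M$ be the supremum of $\langle\xi,v-\ell\rangle$ over monotone $v$ on $Q$ that equal $\ell$ on $\partial Q$. Let $\mathcal M_s$ be the same supremum under the additional constraint $v(0)\ge s\theta$. We claim that
$$\mathcal M-\mathcal M_{1-2\epsilon}-o_P(\theta^d)\le\tfrac T2\Lambda(\theta)\le\mathcal M-\mathcal M_1+o_P(\theta^d).\tag{6.2}$$

On $2Q$, the quadratic term in $\mathcal E$ is $O_P(\theta^{d+2}/T)=o_P(\theta^d)$ for all the functions that we use.

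Let $u^Q$ be obtained by truncating $u$ on $2Q$ between the monotone functions $\ell\pm\operatorname{dist}(\cdot,\partial Q)$. It equals $\ell$ on $\partial Q$, and it differs from $u$ only within distance $h$ of $\partial Q$. Cover this layer by $O((\theta/h)^{d-1})$ cubes of side $h$. Lemma 1 shows that the change in the noise term is $\prec h\theta^{d-1}$. So $\mathcal E(u^Q)=\mathcal E(u)+o_P(\theta^d)$.

For the upper bound in (6.2), replace $u^Q$ inside $Q$ by the optimizer of $\mathcal M_1$. Since $u(0)<\theta$, concavity shows that the constraints $v(0)\ge\theta$ and $v(0)=\theta$ give the same maximum of $\mathcal E$.

For the lower bound, define on $Q$
$$u_1=u\vee(\tilde u-2\epsilon\theta),\qquad u_2=\tilde u\wedge(u+2\epsilon\theta),$$
and extend them outside $Q$ by $u$ and $\tilde u$ respectively. Both are monotone by (6.1). They lie between $u$ and $\tilde u$, and $u_1+u_2=u+\tilde u$. By concavity, $\mathcal E(u_1)+\mathcal E(u_2)\ge\mathcal E(u)+\mathcal E(\tilde u)$. Since $\mathcal E(u_2)\le\mathcal E(u)$, it follows that $\mathcal E(\tilde u)\le\mathcal E(u_1)$.

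After the same modification near $\partial Q$, the function $u_1$ is admissible for $\mathcal M_{1-2\epsilon}$ and equals $u^Q$ outside $Q$. On the other hand, $\mathcal E(u)$ is at least the value obtained by replacing $u^Q$ inside $Q$ by the optimizer of $\mathcal M$. This proves (6.2).

**(Step 3: the limits).** Adding a point with mark $\xi$ changes any supremum in this step by at most $C|\xi|\theta$. By (T2), each has variance $O(\theta^{d+2})=o(\theta^{2d})$. In particular, $\theta^{-d}\mathcal M\to\tau|Q_1|$ in probability.

Apply Lemma 3(a) to $g=\ell+\psi$, where $\psi$ nearly attains $\mathrm{Cap}_d$ and $\psi(0)>1$. For $Q_1$ large, this gives
$$\theta^{-d}\mathcal M_1\ge\tau(|Q_1|-\mathrm{Cap}_d)-\epsilon-o_P(1).$$
It remains to show that
$$\theta^{-d}\mathcal M_s\le\tau(|Q_1|-s^d\mathrm{Cap}_d)+o_P(1).\tag{6.3}$$

Let $\mathcal G$ be the class of monotone $g$ on $\mathbb R^d$ with $g=\ell$ outside $Q_1$ and $g(0)\ge s$. For a bracket $g^-\le g^+$ with $g^\pm-\ell$ bounded and compactly supported, put
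$$\Gamma(g^-,g^+)=\mathbb E\sup\{\langle\xi,v-\ell\rangle:v\text{ monotone},\ g^-_\theta\le v\le g^+_\theta\}.$$
This quantity is concave in the pair, and it is unchanged when $g^\pm-\ell$ are translated. By Jensen's inequality, it does not decrease when $g^\pm$ are convolved with a smooth symmetric density $\varrho$ supported in $[-\eta,\eta]^d$.

For any $\delta'>0$, rounding values on a fine grid covers $\mathcal G$ by finitely many brackets with $\int(g^+-g^-)\le\delta'$. If such a bracket contains $g\in\mathcal G$, its convolution lies within $\delta'\|\varrho\|_\infty$ of $g*\varrho$.

Put $\bar g=(1-\eta)g*\varrho+\eta\ell$. These functions satisfy the hypotheses of Lemma 3, uniformly in $g$, on the $\eta$-enlargement $Q_1'$ of $Q_1$. By monotonicity, $(\bar g-\ell)(\eta\mathbf 1)\ge s-C\eta$. The definition of $\mathrm{Cap}_d$ and scaling therefore give
$$\int_{Q_1'}G(\nabla\bar g)\le|Q_1'|-(s-C\eta)^d\mathrm{Cap}_d.$$

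The map $v\mapsto(1-\eta)v+\eta\ell$ multiplies $\langle\xi,v-\ell\rangle$ by $1-\eta$. So Lemma 3(b), with $\delta'$ small, gives
$$\theta^{-d}\Gamma\le\tau(|Q_1|-s^d\mathrm{Cap}_d)+O(\eta).$$
The variance bound for the finitely many brackets yields (6.3). Letting $\epsilon\to0$ in (6.2) gives $\frac T2\Lambda(\theta)=(\tau\mathrm{Cap}_d+o_P(1))\theta^d$, and $\theta^d=\lambda^dT$.

**(Step 4: positivity).** Let $\psi$ be admissible. Write the level surfaces of $\ell+\psi$ as $z=c-\zeta_c(y)$. Since $\int\nabla\psi=0$, the integrand defining $\mathrm{Cap}_d$ may be replaced by the arithmetic mean minus the geometric mean of $\mathbf 1+\nabla\psi$. This expression is homogeneous of degree one, so changing variables from $z$ to $c$ gives
$$\int[1-G(\mathbf 1+\nabla\psi)]=d^{-1/2}\iint[1-G(\mathbf 1+\nabla\zeta_c)]\,dy\,dc\ge c_0\iint|\nabla\zeta_c|^2\,dy\,dc .$$
For $c\in(1/2,1)$, the function $\zeta_c$ is compactly supported and uniformly Lipschitz, and $\zeta_c(0)\ge1/2$. Since $\dim H\ge3$, the Sobolev inequality bounds $\int|\nabla\zeta_c|^2$ below by a positive constant. ∎

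## 7. Proofs of Theorems 1 and 3

For $d\ge4$, both theorems follow from Theorem 2. Let $d\in\{2,3\}$ and $h=T^{1/d+\epsilon}$, with $\epsilon$ small. By Lemma 2 and (5.8), w.o.p. $|u-\ell|\le h$ for $|x|\le Ch$.

Let $\mathrm{out}(c)=\max_US_c(U)-\max_{U\not\ni0}S_c(U)$. It vanishes for $c\ge u(0)$. By (5.1) and (5.2), $\Lambda=\Lambda^++\Lambda^-$, where
$$\Lambda^+(\theta)=\frac2T\int_\theta^\infty\mathrm{out}(c)\,dc$$
and $\Lambda^-$ is its mirror image. At most one of the two terms is nonzero.

For $|c|\le2h$, the set $\{u>c\}\cap\{x\le0\}$ lies in $[-Ch,0]^d$. Removing it from $\{u>c\}$ and applying Lemma 1 gives
$$\mathrm{out}(c)\prec h^{d-1}+h^{d+1}/T\le T^{1-1/d+C\epsilon}.\tag{7.1}$$

### 7.1. Proof of Theorem 3

By (7.1), $\Lambda(u(0)-T^{1/d-C'\epsilon})\to0$ for large $C'$. This gives the lower bound on the length.

For the upper bound, it suffices to show that $\Lambda(\theta)\to\infty$ for $\theta=T^{1/d+\nu}$ and every small $\nu>0$. If $d=2$, then $\tilde u-u\ge\theta/2$ on $[0,\theta/8]^2$. So (5.10) gives $\Lambda(\theta)\ge c_0\theta^4/T^2\to\infty$.

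Let $d=3$. Take $\epsilon<\nu/4$, and take $\alpha>2/3$ with $\alpha/2<1/3+\epsilon$. Put $s=\nu/4$ and $\rho=T^{1/2-s}$.

For $c\in[\theta/2,\theta)$ we have $\tilde\zeta_c(0)\ge c$, so $\tilde\zeta_c\ge\theta/4$ for $|y|\le c_0\theta$. Also $\tilde\zeta_c\ge\zeta_c\ge-h$. For a small constant $\delta'$, put
$$\varphi_1(y)=\delta'\theta(c_0\theta/|y|)^s,\qquad\varphi=\varphi_1-\delta'\theta(c_0\theta/\rho)^s-h .$$
Then $\tilde\zeta_c\ge\varphi$ for $c_0\theta/2\le|y|\le c_0\theta$ and for $\rho\le|y|\le2\rho$.

Suppose $\tilde\zeta_c-\varphi$ has a negative minimum at a point $y_1$ between these regions. Put $\kappa=\varphi_1(y_1)/|y_1|^2$. The slope of $\varphi$ is $O(\delta')$, and $\Delta\varphi(y_1)=s^2\kappa$. Since $\varphi_1(y_1)\ge\theta T^{-s/2}$, we have $r(\kappa)=o(|y_1|)$, and the field on $\mathcal Z$ is $O(\theta/T)=o(\kappa)$. This contradicts the mirror image of (5.4).

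Hence $\tilde\zeta_c\ge\varphi\wedge(\theta/4)\ge3\theta T^{-s}$ for $|y|\le\rho/2$. It follows that $\tilde u-u\ge\theta T^{-s}$ on $\{|y|\le\rho/2,\ \theta/2\le z\le3\theta/4\}$. By (5.10), $\Lambda(\theta)\ge c_1\theta^3T^{-1-4s}=c_1T^{2\nu}\to\infty$. ∎

### 7.2. Proof of Theorem 1

By reflection it suffices to prove that $\limsup\mathbb P(\Lambda^+(0)>s^2)\le1-\Phi(s)$ for $s>0$. Put
$$R=T^{0.65},\qquad Q=[-R,R]^d,\qquad\beta=T^{0.22},\qquad Z=\tfrac12T^{1/2+\epsilon}.$$
By (7.1), $\Lambda^+(0)=\Lambda^+(\beta)+o_P(1)$.

**(Step 1: a local upper bound).** Let $u'$ maximize $\mathcal E$ on $Q$ with boundary values $\ell+Z$. Let $\mathrm{out}'(c)$ be the analogue of $\mathrm{out}(c)$ for this problem. By Lemma 2, w.o.p. $u\le\ell+Z$ on $\partial Q$.

Let $U'$ be an optimal set of the local problem at level $c\in[\beta,h]$, subject to $0\notin U'$. Then $W=(\{u>c\}\cap Q)\setminus U'$ misses $\partial Q$. Removing $W$ from $\{u>c\}$ and adding it to $U'$ shows that
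$$\mathrm{out}(c)\le S_c(W)\le\mathrm{out}'(c).$$
Since $u(0)\le h$, we obtain
$$\Lambda^+(\beta)\le L:=\frac2T\int_\beta^h\mathrm{out}'(c)\,dc .$$
If $u'(0)\le\beta$, then $L=0$. Lemma 2, and Lemma 6 with $a=0.21$, therefore give
$$\mathbb P(L>0)\le\tfrac12+o(1).\tag{7.2}$$

**(Step 2: the Lipschitz property).** Let $\mathcal K$ be the convex set of monotone functions $Q\to[\beta,h]$ whose boundary values are $\ell+Z$ truncated to $[\beta,h]$. Let $\mathcal K_0$ consist of those with value $\beta$ at the origin. Let $g$ and $\tilde g$ maximize $\mathcal E$ over $\mathcal K$ and $\mathcal K_0$.

By (5.1) and (5.2), $L=\frac2T[\mathcal E(g)-\mathcal E(\tilde g)]$. Given the design, $\nabla_\xi L=2(g-\tilde g)/T$, while strong concavity gives $\|g-\tilde g\|^2\le T^2L$. Hence $\sqrt L$ is a 1-Lipschitz function of $\xi$.

**(Step 3: conditioning on the design).** To apply (T1) we need a conditional form of (7.2). Let $\chi:[0,\infty)\to[0,1]$ be smooth, with $\chi(0)=0$ and $\chi=1$ on $[\eta^2,\infty)$. We show that $\mathrm{Var}\,\mathbb E[\chi(L)\mid X]\to0$.

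Up to a term that does not depend on the fitted function, a point $(x,\xi)$ with fitted value $v$ contributes to $\mathcal E$ the amount
$$e(v)=\xi(v-\beta)-m_x(v),\qquad m_x(v)=\frac{(v-\beta)(v+\beta-2f(x))}{2T}=O(hR/T).$$
Add such a point to $\mathcal P$, and let $g^*$ be the new maximizer over $\mathcal K$. The maximum changes by $e(g(x))+\mathsf r$, where
$$0\le\mathsf r\le e(g^*(x))-e(g(x))\le Ch(1+|\xi|).$$
Write $\mathbb E_\xi$ for the expectation over the new mark. The Mecke formula and Lemma 1 give
$$\mathbb E\int_Q\mathbb E_\xi\mathsf r\,dx\le\mathbb E\langle\xi,g-\beta\rangle+\mathbb E\Big|\sum_im_{X_i}(g(X_i))-\int_Qm_x(g(x))\,dx\Big|\le T^{\epsilon}hR^{d-1}.$$
Here we used that $m_x(g(x))$ is a linear combination of a bounded number of monotone functions of size $O(hR/T)$. The corresponding remainder $\tilde{\mathsf r}$ for $\mathcal K_0$ obeys the same bounds.

The change in $L$ is $\frac2T[e(g(x))-e(\tilde g(x))+\mathsf r-\tilde{\mathsf r}]$. The term linear in $\xi$ in $e(g(x))-e(\tilde g(x))$ has mean zero. By Taylor's formula, the change in $\chi(L)$ therefore has $\mathbb E_\xi$-mean
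$$O\big(hR/T^2+\mathbb E_\xi(\mathsf r+\tilde{\mathsf r})/T\big).$$
Apply the Poincaré inequality to the unmarked process, and use $\mathbb E_\xi(\mathsf r+\tilde{\mathsf r})\le Ch$. This yields
$$\mathrm{Var}\,\mathbb E[\chi(L)\mid X]\le C\frac{h^2R^{d+2}}{T^4}+CT^\epsilon\frac{h^2R^{d-1}}{T^2}.$$
Both terms tend to zero for $d=2,3$ when $\epsilon$ is small.

With (7.2), this gives $\mathbb P(\sqrt L>\eta\mid X)\le\frac12+o_P(1)$. By Step 2 and (T1),
$$\mathbb P(\sqrt L>\eta+s\mid X)\le1-\Phi(s)+o_P(1).$$
Take expectations and let $\eta\to0$. ∎

## 8. Remaining proofs

### 8.1. Proof of Lemma 1

It suffices to bound $\mu(Q\cap U)$. For $0\le j\le J=\lfloor\log_2r\rfloor$, let $U_j$ be the union of the dyadic subcubes of side $r2^{-j}$ contained in $U$. Each two-dimensional slice of $U_j$ is bounded by a lattice path. So there are at most $\exp(C2^{j(d-1)})$ possibilities for $U_j$.

A chain of subcubes in the direction $\mathbf 1$ contains at most two that meet both $U$ and its complement. Hence $|U_j\setminus U_{j-1}|\le Cr^d2^{-j}$. Likewise, $(Q\cap U)\setminus U_J$ lies in one of $\exp(Cr^{d-1})$ sets of volume $O(r^{d-1})$.

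Apply Bernstein's inequality and a union bound to each increment, and to the total variation of $\mu$ on the last family of sets. For $s\ge1$, with probability at least $1-Ce^{-s}$,
$$\mathcal N(Q)\le Cs\Big(r^{d-1}+\sum_{j\le J}r^{d/2}2^{j(d-2)/2}\Big).$$
The sum is $O(r^{d-1})$ for $d\ge3$, and $O(r(1+\log r))$ for $d=2$. Uniformity follows by enclosing each cube in an integer cube of comparable size. Bernstein's inequality applies equally to the i.i.d. sample. ∎

### 8.2. Proof of Lemma 2

Put $\delta=\sqrt t$ and $c=f(x)+Z+t^\epsilon\delta$, and suppose $u(x)>c$. Let $J$ be a large constant. The point $x+J\delta\mathbf 1$ lies in the box. Otherwise monotonicity and the boundary values would give $u(x)\le f(x)+Z+CJ\delta$.

For $j\le J$, put $W_j=\{u>c\}\cap\{x'\le x+j\delta\mathbf 1\}$. On $W_j$ we have $f\le c-Z-t^\epsilon\delta/2$. So $W_j$ avoids any prescribed boundary values, and (5.2) gives $S_c(W_j)\ge0$.

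Let $n_j$ be the number of cubes of a grid of mesh $\delta$ that meet $W_j$. Lemma 1 shows that $W_j$ contains at most $t^{-3\epsilon/4}\delta^dn_j$ design points.

If a grid cube meets $W_{j-2}$, its translate by $\delta\mathbf 1$ is contained in $W_j$. So $W_j$ contains at least $\delta^dn_{j-2}/2$ design points. Hence $n_j\ge t^{\epsilon/2}n_{j-2}$. For large $J$ this contradicts $1\le n_0$ and $n_J\le t^C$.

For the LSE, the same argument applies with $Z=0$. It uses only the monotonicity of $f$ and the bound $|f-\ell|\le C\sqrt T$ near $x$. ∎

### 8.3. Proof of Lemma 3

For a box $B$ and $p\in(0,\infty)^d$, let $m(B,p)$ be the expected supremum of $\langle\xi,v-p\cdot x\rangle$ over monotone $v$ with $v=p\cdot x$ on $\partial B$.

The quantity $m(B,\mathbf 1)$ is positive, translation invariant and, by gluing, superadditive. By Lemma 1 it is $O(|B|)$ for large cubes. Hence $\tau=\sup_Bm(B,\mathbf 1)/|B|$ is finite, and it is the limit of this ratio as all sides of $B$ tend to infinity. A diagonal map of determinant one then gives
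$$m(B,p)\le\tau G(p)|B|,$$
with asymptotic equality for large cubes, locally uniformly in $p$.

For (a), tile $RQ$ by cubes $B$ of large but bounded side. Let $\ell_B$ be the affine function tangent to $g_R$ at the centre of $B$. Let $v_B$ be the optimizer with boundary values $\ell_B$, and put
$$v=g_R+(1-\eta)(v_B-\ell_B)\quad\text{on }B.$$
For large $R$ this function is monotone, because $g_R-(1-\eta)\ell_B$ is monotone on $B$. Sum over $B$ and take $\eta$ small.

For (b), tile $RQ$ by cubes $B$ of side $\eta R$, and take $\delta=\eta^2$. On $B$ we have $|v-\ell_B|\le b:=C\eta^2R$. Truncate $v$ between the monotone functions $\ell_B\pm\operatorname{dist}(\cdot,\partial B)/K$. The result is admissible for $m(B,\nabla\ell_B)$, and it differs from $v$ only in a layer of width $Kb$.

Cover this layer by cubes of side $b$. By Lemma 1, the expected supremum of the change in $\langle\xi,v\rangle$ is at most $C\eta|B|$. Since $\mathbb E\langle\xi,\ell_B-g_R\rangle=0$, summing over $B$ proves (b). ∎

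### 8.4. Proof of Lemma 4

Let $R=1/\kappa$, and let $\chi$ be a smooth probability density supported in $Q_0/4$. For small $\eta>0$, consider a monotone competitor $f-\eta\chi_R+w'$, where $w'$ is bounded and vanishes on the boundary.

Optimality gives $\langle\xi-w/t,\,w'-w-\eta\chi_R\rangle\le0$. Therefore
$$\frac\eta t\langle w,\chi_R\rangle\le\eta\langle\xi,\chi_R\rangle+\langle\xi,w\rangle-\langle\xi,w'\rangle+\frac{\|w'\|^2}{4t}.$$
The function $w\chi_R$ is a difference of monotone functions of size $O(R^2)$. By Lemma 1, $\langle w,\chi_R\rangle-\int w\chi_R\prec R^{d+1}$. Take expectations and divide by $R^d$. Since $\kappa t=t^a$, we obtain
$$\frac\eta{\kappa t}\int\chi(x)\,\mathbb Ew(Rx)\,dx\le R^{-d}\big(\mathbb E\langle\xi,w\rangle-\mathbb E\langle\xi,w'\rangle\big)+o(1).$$
With $w'=0$, Lemma 1 bounds the right side by $t^{o(1)}$. This proves the first claim.

For $d\ge3$, take $w'$ from Lemma 3(a) with $g=F-\eta\chi$. Bound $\mathbb E\langle\xi,w\rangle$ by Lemma 3(b), which applies because $w\prec\sqrt t$ and $R=t^{1-a}$. Up to an arbitrarily small error, the right side is at most
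$$\tau\int[G(\nabla F)-G(\nabla F-\eta\nabla\chi)]=\eta\frac\tau d\int\chi\sum_k\frac{\partial_k^2F}{(\partial_kF)^2}+O(\eta^2).$$
Here we used $G(\nabla F)=1$ and integrated by parts. The sum equals $\operatorname{tr}M$ at the origin. Take $Q_0$ small and then $\eta$ small, and choose a point at which $\mathbb Ew$ does not exceed its $\chi$-average. ∎

### 8.5. Proof of Lemma 5

Condition on the number $m$ of points in $Q_0/\kappa$, so that they are i.i.d. Let $n_\Sigma$ be the number in $\Sigma$. Let $w^{(j)}$ be the error computed without the $j$th point, and let $D_j$ be the change in $\Xi$ when that point is restored.

If the restored point has mark $s_j=w^{(j)}(X_j)/t$, then the fit does not change. Moreover $|s_j|\le1$. Hence
$$D_j=\mathbf 1_\Sigma(X_j)\,w^{(j)}(X_j)+\int_{s_j}^{\xi_j}\partial_{\xi_j}\Xi .$$
The one-dimensional Gaussian Poincaré inequality bounds the mean square of the integral, over $\xi_j$, by $C\,\mathbb E_{\xi_j}(\partial_{\xi_j}\Xi)^2$. Since projections onto convex sets are contractions, $\sum_j(\partial_{\xi_j}\Xi)^2\le t^2n_\Sigma$.

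Consider the Doob martingale of $\Xi$, with filtration $(\mathcal A_j)$. By exchangeability of the unrevealed points, its $j$th increment has conditional variance at most
$$\mathbb E[D_j^2\mid\mathcal A_{j-1}]\le\frac{Ct^2\,\mathbb E[n_\Sigma\mid\mathcal A_{j-1}]}{m-j+1}.$$
Also $|D_j|\le Ct(1+|\xi_j|)\sqrt{n_\Sigma}$. Applying (T3) with large $p$ gives $\Xi-\mathbb E[\Xi\mid m]\prec t|\Sigma|^{1/2}$.

The same bound for $\mathbb E[D_1^2\mid m]$ shows that consecutive values of $\mathbb E[\Xi\mid m]$ differ by $O(t(|\Sigma|/\mathbb Em)^{1/2})$. Since $m-\mathbb Em\prec(\mathbb Em)^{1/2}$, the lemma follows. ∎

### 8.6. Proof of Lemma 6

Take a reference problem $(f^+,u^+)$ with $M=4(K+1)I$ on $H$. Place its point $x^*$ at $x^+=t^\epsilon\mathbf 1$, with gradient $\mathbf 1$ and $f^+(x^+)=0$. Let $A=\{|y|\le\rho,\ |z|\le t^{1/2+3\epsilon}\}$ and $b=C\kappa t^{1+6\epsilon}$. By (5.3),
$$f^++b>f+\kappa|y|^2\quad\text{on }A.$$

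For $|c|\le2t^{1/2+\epsilon}$, consider $W=(\{u>c\}\setminus\{u^+>c-b\})\cap A$. The bounds on $u-f$ and $u^+-f^+$ give $\kappa|y|^2\le2t^{1/2+\epsilon}$ and $|z|\le Ct^{1/2+2\epsilon}$ on $W$. So $W$ misses $\partial A$, and by comparison it contains no design point.

W.o.p. there is a design point in $[0,x^+]$. It follows that $u(0)\le A_++b$, where $A_+=u^+(x^+)$. By Lemma 4, $\mathbb EA_+\le b$. The reflected construction gives a variable $A_-$, with the law of $-A_+$, such that $u(0)\ge A_--b$ w.o.p. This proves the bound on the mean.

The variable $A_+-A_-+2b$ is nonnegative w.o.p., is polynomially bounded, and has mean at most $4b=o(\beta)$. By Markov's inequality,
$$\mathbb P(A_+>\beta/2)\le\mathbb P(A_->0)+o(1)=\mathbb P(A_+<0)+o(1).$$
The events $\{A_+>\beta/2\}$ and $\{A_+<0\}$ are disjoint. So the first has probability at most $1/2+o(1)$. ∎

### 8.7. Proof of Lemma 7

**(Step 1: height).** For small $\epsilon$, put
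$$\kappa=t^{\alpha/2-1+\epsilon},\qquad\varphi=\kappa(t^{1+5\epsilon}+|y|^2),\qquad\kappa\rho_1^2=t^{1/2+2\epsilon}.$$
Then $\rho_1=o(t^b)$, $\kappa\rho_1\to0$ and $r=r(\kappa)=o(\sqrt t)$.

The hypotheses on $u-f$ and $f-\ell$ give $|\zeta_c|\le t^{1/2+2\epsilon}/8$ for $|y|\le\rho_1$. So $\zeta_c<\varphi$ for $\rho_1/2\le|y|\le\rho_1$.

Suppose $\zeta_c-\varphi$ has a positive maximum at $y_1$, and let $q=2\kappa y_1$. On $\mathcal Z$ we have
$$z-c\le-\varphi(y_1)+|q|r+\kappa r^2,\qquad|f-z|\le Kt^{-\epsilon}\kappa|x|^2,\qquad|z|\le Ct^{1/2+2\epsilon}.$$
Thus $f-c\le-(1-o(1))\varphi(y_1)$ on $\mathcal Z$. The field is therefore at most $-\varphi(y_1)/(2t)\le-\kappa t^{5\epsilon}/2$. Since $\Delta\varphi=O(\kappa)$, this contradicts (5.4).

Together with reflection, this shows that for every $\epsilon>0$, w.o.p.,
$$|\zeta_c|\le N:=t^{\alpha/2+\epsilon}\quad\text{for }|y|\le3\sqrt t .$$

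**(Step 2: a mean value inequality).** Write $\zeta=\zeta_c$. Consider a ball of radius $\rho/4$ centred at $y$, and a number $\kappa\in[t^{-C},t^{-1/C}]$ with $\kappa\rho\to0$ and $r(\kappa)=o(\rho)$. Suppose that the field is $o(\kappa)$ on the sets $\mathcal Z$ above this ball. Suppose also that
$$\zeta(y+v)-\zeta(y)\le q\cdot v+\chi(v)\qquad(|v|\le\rho/4),$$
where $q\to0$ and $\chi$ is $C\kappa\rho$-Lipschitz. We claim that the average of $\chi$ over the sphere $|v|=\rho/4$ is at least $-o(\kappa\rho^2)$.

Fix $\eta>0$, and approximate $\chi$ within $\eta\kappa\rho^2$ by a function that is smooth at scale $\rho$. Let $\varphi$ be the harmonic extension of its boundary values, plus $\eta\kappa(\rho^2/16-|v|^2)$. Then $|\nabla^j\varphi|\le C_\eta\kappa\rho^{2-j}$ for $j=1,2,3$, and $\Delta\varphi=-2(d-1)\eta\kappa$.

By (5.4), the maximum of $\zeta(y+v)-\zeta(y)-q\cdot v-\varphi(v)$ is attained within distance $r(\kappa)$ of the sphere. So this maximum is at most $2\eta\kappa\rho^2$. Evaluating at $v=0$ and letting $\eta\to0$ proves the claim.

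**(Step 3: doubling of variables).** Put $\omega(\rho)=t^{2\epsilon}\rho^\alpha$ and $\mu=t^{3\epsilon/(1-\alpha)}$. We claim that
$$\zeta(y)-\zeta(y')-\omega(|y-y'|)-2N|y|^2/t\le\mu\qquad(|y|,|y'|\le3\sqrt t).\tag{8.1}$$
Taking $y=0$ or $y'=0$ in (8.1) gives the Hölder bound.

Suppose (8.1) fails. Let $(y,y')$ maximize its left side, and put $\rho=|y-y'|$. Since $\zeta$ is Lipschitz and bounded by $N$, we have $|y|\le\sqrt t$, $\omega(\rho)\le2N$ and $c_0\mu\le\rho=o(\sqrt t)$.

Put $\kappa=\omega(\rho)/\rho^2$. Then $\kappa\rho\to0$, $r(\kappa)=o(\rho)$ and $N/t=o(\kappa)$. The field on the relevant sets $\mathcal Z$ is $O(N/t)$, so Step 2 applies at both $y$ and $y'$.

By maximality, for $|v|,|v'|\le\rho/4$,
$$[\zeta(y+v)-\zeta(y)]-[\zeta(y'+v')-\zeta(y')]\le q\cdot v-q'\cdot v'+\Psi(v,v').$$
The right side is the increment of the two penalty terms in (8.1), split into its linear part and a remainder $\Psi$. We have $q,q'\to0$, and $\Psi$ is $C\kappa\rho$-Lipschitz. Define
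$$\chi(v)=\inf_{v'}\big[\zeta(y'+v')-\zeta(y')-q'\cdot v'+\Psi(v,v')\big],\qquad\chi'(v')=\sup_v\big[\chi(v)-\Psi(v,v')\big].$$
Both functions are $C\kappa\rho$-Lipschitz, and they satisfy
$$\zeta(y+v)-\zeta(y)\le q\cdot v+\chi(v),\qquad\zeta(y'+v')-\zeta(y')\ge q'\cdot v'+\chi'(v'),$$
$$\chi(v)-\chi'(v')\le\Psi(v,v').$$

Let $e=(y-y')/\rho$, and let $v'=v-2(v\cdot e)e$ be the mirror image of $v$. By Step 2 and its reflection, the average of $\Psi(v,v')$ over the sphere $|v|=\rho/4$ is at least $-o(\kappa\rho^2)$.

On the other hand, this average equals the average of $\omega(\rho+2v\cdot e)-\omega(\rho)$, plus $O(N\rho^2/t)$. By strict concavity of $\omega$, it is at most $-c_1\kappa\rho^2$. This contradiction proves (8.1). ∎
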